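# Closed geodesics in random quadrangulations of large genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limiting law of the lengths of the short closed geodesics in a uniform bipartite quadrangulation with $n$ faces and genus $g$, whenever $g\to\infty$ and $g/n\to\theta<1/2$. For $\theta>0$, the numbers of primitive closed geodesics of lengths $2,4,6,\dots$ become independent Poisson variables with explicit means. For $\theta=0$, the lengths multiplied by $(90g/n)^{1/4}$ converge to the Poisson process that Mirzakhani and Petri found for random hyperbolic surfaces. This gives the limiting law of the systole of a random quadrangulation, and of the face-width of a random map. The proof combines the slice decomposition with an exact formula for cutting quadrangulations along closed geodesics.

## 1. Introduction

Random maps and random hyperbolic surfaces are two of the main models for a typical surface of large genus, and they are expected to have much in common. On the discrete side, maps whose genus is proportional to their size have hyperbolic local limits [1], and triangulations in this regime have logarithmic diameter [2]. Neither result detects the shortest non-contractible cycles, which are few and lie far from a typical vertex.

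For hyperbolic surfaces these cycles are well understood. Mirzakhani and Petri [3] proved that, under the Weil–Petersson measure, the lengths of the primitive closed geodesics converge in large genus to a Poisson process of intensity
$$\frac{\cosh L-1}{L}\,dL .\tag{1.1}$$
The same process was then found for one-face maps by Janson and Louf [4], for metric maps with a fixed number of faces by Barazer, Giacchetto and Liu [5], and for the tight geodesics of hyperbolic surfaces with many cusps by Budd and Lions [6].

In [4, 5], closed geodesics are just non-backtracking cycles of the graph. In a quadrangulation, a cycle can be deformed across faces and almost all short cycles are contractible, so one has to count homotopy classes. Much less is known there. Guitter [7] studied shortest non-contractible loops on the torus. Louf [8] showed that, when the genus is proportional to the size, non-separating cycles of bounded length exist with probability bounded away from zero. To our knowledge, the law of the systole was not known for uniform quadrangulations in any regime of prescribed, growing genus.

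Our starting point is an idea of Bouttier and Guitter [9]. They coded a planar quadrangulation with a boundary by the path formed by the distances along that boundary. Each descending step carries an independent piece, which can be viewed as a slice bounded by leftmost geodesics. They also counted maps carrying a loop by gluing two boundaries. Slices were later adapted to annuli [10, 11] and to boundaries of minimal length in any genus [12].

In this paper we use these ideas to obtain the short length spectrum of uniform quadrangulations, for every genus tending to infinity with $g/n\to\theta<1/2$. The answer is (1.1) or an exact lattice version of it. Its unit of length is fixed by the parameter $x$ that governs the planar distance statistics of [9]. The overall plan, namely an integration formula, a hyperbolic sine estimate and the method of moments, is that of [3].

Section 2 states the results. Section 3 is combinatorial: we recall the slice formulas in Sect. 3.1, derive a recursion for tight boundaries in Sect. 3.2, and prove the cutting formula in Sect. 3.3. Section 4 is analytic: we estimate the generating functions in large genus in Sects. 4.1 and 4.2, and pass to a fixed number of faces in Sect. 4.3. Section 5 proves the Poisson limits, and Section 6 contains final comments.

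## 2. Main results

We collect the statements here and postpone all derivations to Sections 3 to 5.

### 2.1. Closed geodesics and tight boundaries: definitions

All maps are drawn on connected oriented surfaces, and their vertices are properly colored black and white. Let $Q_g^n$ be the number of quadrangulations of genus $g$ with $n$ faces and a marked edge. This is the usual number of rooted bipartite quadrangulations. The unrooted ones, counted with their inverse symmetry factor, number $F_g^n=Q_g^n/(2n)$.

The *length* of a free homotopy class of closed curves is the minimal length of a closed walk in it, and is even. A class is *primitive* if it is non-trivial and not a proper power. We denote by $N_\ell$ the number of unoriented primitive classes of length $2\ell$.

A *quadrangulation with $k$ boundaries* has $k$ labeled faces of arbitrary even degrees, each rooted at a black corner. Its other faces are quadrangles and receive a weight $t$. Boundaries need not be simple or disjoint, and they count as holes for homotopy. A boundary is *tight* if its contour is a shortest walk in its class. We write $W_g(p_1,\dots,p_k)$ for the generating function with boundary lengths $2p_i$, and $T_g(\ell_1,\dots,\ell_k)$ for that with tight boundaries of lengths $2\ell_i$. The pair $(g,k)$ is *stable* if $d=2g-2+k\ge1$.

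A *multicurve* on a closed surface $\Sigma$ is an isotopy class of ordered tuples of disjoint, oriented, non-contractible simple curves, no two of them parallel. Cutting along it gives stable pieces. Its *type* records the genera of the pieces and the piece adjacent to each side of each curve. It is *separating* if there are at least two pieces.

Gluing boundaries does not always produce a map, so we need a slightly larger class. A *diagram* $\mathcal D$ on $\Sigma$ is a finite system of closed curves with only transverse double points, called *crossings*, whose complementary *regions* are properly colored black and white. The length of a curve is its number of intersections with $\mathcal D$. Quadrangulations are dual to the diagrams whose regions are all disks, with crossings corresponding to faces.

For a multicurve $\gamma$, the pair $(\mathcal D,\gamma)$ is *admissible* if the components of $\gamma$ have positive lengths and have disjoint simple shortest representatives that cut all regions into disks. Every multicurve on a quadrangulation is admissible. We write $\mathrm{Aut}(\mathcal D,\gamma)$ for the group of orientation-preserving homeomorphisms fixing $\gamma$ and the colored diagram, up to isotopies preserving $\mathcal D$.

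### 2.2. Discrete results

As in [9], define power series in $t$ by
$$R=1+3tR^2,\qquad f=tR^2,\qquad x=f\,(1+x+x^2).\tag{2.1}$$
For $0<t<1/12$ we put $x=e^{-\kappa}$, so that $1/f=1+2\cosh\kappa$ and $\kappa$ ranges over $(0,\infty)$. We normalize tight boundaries by
$$u_g(\ell_1,\dots,\ell_k)=R^{-\ell_1-\dots-\ell_k}\,T_g(\ell_1,\dots,\ell_k).$$

The first result is a *cutting formula*. For $g\ge2$, a given type with $k$ components, and given lengths $2\ell_1,\dots,2\ell_k$,
$$\sum_{(\mathcal D,\gamma)\ \mathrm{admissible}}\frac{t^{\#\mathrm{crossings}}}{|\mathrm{Aut}(\mathcal D,\gamma)|}=\frac1{\ell_1\cdots\ell_k}\prod_{\mathrm{pieces}}u_{\mathrm{piece}} .\tag{2.2}$$
Here $1/\infty=0$, and $u_{\rm piece}$ is $u$ evaluated at the genus and boundary half-lengths of the piece. This is an analog of Mirzakhani's integration formula [13]; see [14] for metric ribbon graphs.

The second result is that, for stable $(g,k)$, $u_g$ is a power series in $x$ with non-negative coefficients. It converges for $|x|<1$, and for $0<x<1$ it satisfies
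$$u_g(\ell_1,\dots,\ell_k)\le s_{\ell_1}\cdots s_{\ell_k}\,V_{g,k},\qquad s_\ell=\frac{\sinh\kappa\ell}{\sinh\kappa},\qquad V_{g,k}=u_g(1,\dots,1).\tag{2.3}$$
We shall see that this bound is sharp in large genus.

### 2.3. Length statistics in large genus

**Theorem.** *Let $g=g_n\to\infty$ with $g/n\to\theta\in[0,1/2)$, and consider a uniform rooted bipartite quadrangulation of genus $g$ with $n$ faces.*

*(i) If $\theta>0$, let $\kappa>0$ be the unique solution of*
$$1-2\theta=\frac{\kappa\,(1+2\cosh\kappa)}{\sinh\kappa\,(2+\cosh\kappa)} .\tag{2.4}$$
*Then $(N_\ell)_{\ell\ge1}$ converges in finite-dimensional distributions to independent Poisson variables with means*
$$\lambda_\ell=\frac{\cosh(2\kappa\ell)-1}{\ell}.\tag{2.5}$$

*(ii) If $\theta=0$, the lengths of the unoriented primitive classes, multiplied by $(90g/n)^{1/4}$, converge in distribution to a Poisson process on $[0,\infty)$ of intensity (1.1).*

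*In both cases, with probability tending to one, the primitive classes in any bounded window of (rescaled) lengths are represented by disjoint simple cycles.*

The two regimes compare as follows.

| genus | length of the shortest geodesics | limiting spectrum |
|---|---|---|
| $g\sim\theta n$ | finite | independent Poisson variables (2.5) |
| $1\ll g\ll n$ | $(n/90g)^{1/4}$ | Mirzakhani–Petri process (1.1) |

The genus may grow arbitrarily slowly in (ii).

### 2.4. Application to the systole and the face-width

The *systole* is the minimal length of a non-contractible cycle. It is attained by a primitive class, so the theorem gives
$$\mathbb P(\mathrm{sys}>2m)\to\exp\Big(-\sum_{\ell=1}^m\frac{\cosh(2\kappa\ell)-1}{\ell}\Big)\qquad(\theta>0),$$
$$\mathbb P\Big(\mathrm{sys}>L\,\big(\tfrac{n}{90g}\big)^{1/4}\Big)\to\exp\Big(-\int_0^L\frac{\cosh s-1}{s}\,ds\Big)\qquad(\theta=0).$$
In particular, the systole is tight when $\theta>0$.

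The *face-width* of a map is the least number of points in which a non-contractible curve can meet it. Tutte's bijection between maps with $n$ edges and bipartite quadrangulations with $n$ faces sends the face-width to half the systole. The same formulas therefore describe the face-width of a uniform rooted map with $n$ edges and genus $g$.

## 3. Closed geodesics: combinatorics

### 3.1. Slices and trumpets

We use three known consequences of the slice decomposition. The first is the disk function of [9]:
$$\mathcal W(z)\equiv\sum_{p\ge0}W_0(p)z^p=(1+w)(1-fw),\qquad z=\frac{w}{R(1+w)^2}.\tag{3.1}$$

The second concerns annuli [10, 11]. Consider an annulus with a rooted outer boundary of length $2p$ and an unrooted tight inner boundary of length $2\ell$. Cutting it along leftmost geodesics codes it by a path of $2p$ steps $\pm1$, with a slice of weight $R$ on each of its $p+\ell$ descents. The generating function is thus $\binom{2p}{p+\ell}R^{p+\ell}$. Taking $p=\ell$ gives
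$$T_0(\ell,\ell')=\ell R^{2\ell}\,\delta_{\ell,\ell'}.\tag{3.2}$$
If the inner boundary is required to be the only shortest cycle in its class, the annulus is called a *trumpet*, and the generating function is $\binom{2p}{p+\ell}R^{p-\ell}$.

The third is the trumpet decomposition of Bouttier, Guitter and Miermont [12]. A map of stable topology is obtained in a unique way by gluing a trumpet on each boundary of a map with tight boundaries. Gluing trumpets with even faces does not affect bipartiteness, so
$$W_g(p_1,\dots,p_k)=\sum_{\ell_1,\dots,\ell_k\ge1}u_g(\ell_1,\dots,\ell_k)\prod_{i=1}^k\binom{2p_i}{p_i+\ell_i}R^{p_i}.\tag{3.3}$$
This also holds for annuli [10], where $u_0(\ell,\ell')=\ell\,\delta_{\ell,\ell'}$. In the variable $w$ of (3.1),
$$\sum_p\binom{2p}{p+\ell}(Rz)^p=J(w)\,w^\ell,\qquad J(w)=\frac{1+w}{1-w}.\tag{3.4}$$

### 3.2. Generating functions for tight boundaries

Let $P=(p_2,\dots,p_k)$. Removing the root edge of the first boundary gives Tutte's equation
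$$\begin{aligned}W_g(p,P)={}&t\,W_g(p+1,P)+\sum_{j\ge2}p_j\,W_g(p+p_j-1,P\setminus p_j)\\&+\sum_{a+b=p-1}\Big[W_{g-1}(a,b,P)+\sum_{\substack{g_1+g_2=g\\P_1\sqcup P_2=P}}W_{g_1}(a,P_1)W_{g_2}(b,P_2)\Big].\end{aligned}$$
Here $W_0(0)=1$, and every other term with a zero argument vanishes. We multiply by $Rz^p\prod_jz_j^{p_j}$, sum over the half-lengths, use (3.3) and (3.4), and divide by $\prod_{j\ge2}J(w_j)$. Three kinds of terms appear.

First, we move the quadrangle term and the terms containing a disk to the left side. Since $R=1+3f$, (3.1) gives
$$R\,\big(1-t/z-2z\mathcal W(z)\big)J(w)=1-f\,(w+1+w^{-1}).$$
This multiplies $\sum_\ell u_g(\ell,\dots)w^\ell$, up to a term independent of $w$.

Second, the splitting terms with stable factors are multiplied by $RzJ(w)^2=w/(1-w)^2$.

Third, we group the $j$-th joining term with the two products in which one factor is an annulus containing boundary $j$. Put $w'=w_j$ and use $z\partial_z=J(w)\,w\partial_w$. The coefficient of $u_g(m,\dots)$ is then
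$$w'\partial_{w'}\left\{\frac{ww'}{1-ww'}\left[\frac{J(w)w^m-J(w')w'^m}{w-w'}+\frac{2w^{m+1}}{(1-w)^2}\right]\right\}.$$
We have $[w^i]J(w)w^m=(i+1-m)_+-(i-1-m)_+$. The coefficient of $w^\ell w'^{\ell'}$ inside the braces therefore telescopes to
$$K(\ell,\ell',m)=(\ell+\ell'-m)_++(\ell-\ell'-m)_+-(\ell'-\ell-m)_+ ,$$
a kernel familiar from Norbury's recursion [15]. It lies in $[0,2\ell]$ and vanishes for $m\ge\ell+\ell'$.

Altogether, with $I=(\ell_2,\dots,\ell_k)$ and $u_g(0,I)=0$, we obtain for $\ell\ge1$
$$u_g(\ell,I)-f\big[u_g(\ell-1,I)+u_g(\ell,I)+u_g(\ell+1,I)\big]=r_g(\ell,I).\tag{3.5}$$
For $d\ge2$, the right side is
$$\begin{aligned}r_g(\ell,I)={}&\sum_{j\ge2}\sum_{m\ge1}\ell_jK(\ell,\ell_j,m)\,u_g(m,I\setminus\ell_j)\\&+\sum_{a,b\ge1}(\ell-a-b)_+\Big[u_{g-1}(a,b,I)+\sum_{\rm stable}u_{g_1}(a,I_1)u_{g_2}(b,I_2)\Big].\end{aligned}\tag{3.6}$$
For $d=1$, the same computation gives $r_1(\ell)=\sum_aa(\ell-2a)_+$ and $r_0(\ell,\ell_2,\ell_3)=2\ell\ell_2\ell_3$. In the latter case, the product of two annuli must be counted in only one of the two groups.

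Since $f$ has no constant term, (3.5) has a unique formal solution, namely
$$u_g(\ell,I)=(1+x+x^2)\sum_{m\ge1}x^{|\ell-m|}\big(1+x^2+\dots+x^{2\min(\ell,m)-2}\big)\,r_g(m,I).$$
By induction on $d$, $u_g$ is a power series in $x$ with non-negative coefficients. For each $x<1$ it is bounded by a polynomial in the $\ell_i$.

Solving (3.5) forward from $\ell=1$ gives instead
$$u_g(\ell,I)=s_\ell\,u_g(1,I)-\frac1f\sum_{m<\ell}s_{\ell-m}\,r_g(m,I).\tag{3.7}$$
Since $r_g\ge0$, applying this to each boundary in turn proves (2.3).

### 3.3. The cutting formula

A class usually has many shortest representatives, and the leftmost one may cross itself. We therefore count all systems of disjoint shortest representatives with signs, and prove that each class is counted once. Curves are taken in general position. We use the bigon criterion and the standard facts on isotopies of curves and arcs from [16, Chapters 1–2].

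*Shortest curves.* A non-simple curve homotopic to a simple one has an embedded monogon or bigon [17]. Erasing the monogon, or exchanging the sides of the bigon, removes double points without adding length. Every simple class thus has a simple shortest representative.

Suppose next that disjoint simple curves $\xi$ cut $\Sigma$ into pieces with tight boundaries, which is certainly so if they are shortest. If another simple curve forms a bigon with $\xi$, take an innermost one. By tightness, its side on $\xi$ is not longer than its other side, so the curve can be pushed across at no cost. Hence:

$(\ast)$ *Any system of disjoint simple curves can be put in minimal position with $\xi$ without increasing lengths.*

It follows that a multicurve always has disjoint simple shortest representatives. It also follows that the curves of $\xi$ are shortest in $\Sigma$, because a simple competitor can be pushed into one of the pieces.

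*A contractible complex.* Fix $(\mathcal D,\gamma)$, and let $\Sigma^\circ$ be $\Sigma$ minus the crossings. A *vertex* is a simple shortest representative of a component of $\gamma$, up to isotopy in $\Sigma^\circ$. A *cell* is a set of vertices that can be drawn disjointly and contains at least one representative of each component. Give the curves of a cell non-negative weights, of sum one for each component. This defines a complex $\mathcal K$ whose cells are products of simplices. A cell with $m_i+1$ representatives of the $i$-th component has dimension $\sum m_i$.

We show that $\mathcal K$ is contractible, by a surgery argument of the kind used in [18]. Fix a $0$-cell $\gamma^0$ and a finite subcomplex $\mathcal K_0$. Consider maps $\phi$ from the vertices of $\mathcal K_0$ to those of $\mathcal K$ that respect components and send cells to cells, starting with the inclusion.

Draw $\gamma^0$ and the image curves as geodesics of a complete hyperbolic metric on $\Sigma^\circ$. Draw the edges and circles of $\mathcal D$ close to their own geodesics, the inessential ones staying away from our curves. All intersection numbers are then minimal at once.

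If an image curve crosses $\gamma^0$, the two form an innermost bigon in $\Sigma$. Among all such bigons, for all image curves, choose one that is minimal for inclusion. Let $c$ be its curve, and let $c'$ be $c$ pushed across it. Then:

- The two sides of the bigon have equal lengths, since $c$ and $\gamma^0$ are both shortest. So $c'$ is a vertex.
- The curve $c'$ can be drawn disjoint from $c$, and it meets $\gamma^0$ fewer times.
- An image curve disjoint from $c$ cannot enter the bigon, because it would bound a smaller one. So it is disjoint from $c'$.

Replacing $c$ by $c'$ gives a new map $\phi'$ such that $\phi(\xi)\cup\phi'(\xi)$ is a cell for every cell $\xi$. Linear interpolation of the weights is a homotopy from $\phi$ to $\phi'$. After finitely many steps, all image curves are disjoint from $\gamma^0$, and we interpolate to the constant map $\gamma^0$. Every finite subcomplex is thus null-homotopic in $\mathcal K$, which proves the claim.

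*Counting cells.* Call a cell *filling* if it cuts all regions into disks. Adding a curve to a filling cell keeps it filling.

Removing a redundant curve also keeps it filling, because this glues a tight annulus to a map. The boundary of a tight annulus is a simple cycle, so each of its regions is attached along at most one arc, and regions remain disks. Since $\mathcal K$ is connected, all cells of an admissible pair are filling. For such a pair, shortest systems that are isotopic in $\Sigma^\circ$ are isotopic through isotopies preserving $\mathcal D$.

Now root each curve of a cell at one of its $\ell_i$ black arcs, which removes all symmetries, and cut. We obtain a map with tight boundaries for each piece of the type. For each $i$ we also obtain a sequence of $m_i$ tight annuli, each with at least one face. Conversely, by $(\ast)$, gluing any such data yields an admissible pair with a rooted cell.

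By (3.2), the cells with given $(m_i)$, counted with inverse symmetry factors, have generating function
$$\prod_{i=1}^k\frac{(R^{2\ell_i}-1)^{m_i}}{\ell_i}\prod_{\rm pieces}T_{\rm piece}.$$
The sum over all $m_i\ge0$ with the sign $(-1)^{\sum m_i}$ replaces the first product by $\prod_i\ell_i^{-1}R^{-2\ell_i}$. This is the right side of (2.2).

The group $\mathrm{Aut}=\mathrm{Aut}(\mathcal D,\gamma)$ acts on $\mathcal K$ with finitely many orbits and finite stabilizers. The contribution of $(\mathcal D,\gamma)$ to the signed sum is
$$e=\sum_{\text{orbits of cells }\xi}\frac{(-1)^{\dim\xi}}{|\mathrm{Stab}\,\xi|}.$$
If $\mathrm{Aut}$ is finite, as it is for a quadrangulation, then $\mathcal K$ is finite and $e=\chi(\mathcal K)/|\mathrm{Aut}|=1/|\mathrm{Aut}|$.

*Infinite symmetry groups.* It remains to prove that $e=0$ when $\mathrm{Aut}$ is infinite. Let $\Omega$ be a region that is not a disk, with a thin neighborhood of $\mathcal D$ removed. Since $\gamma^0$ is shortest, none of its subarcs that has both endpoints in $\Omega$ and meets $\mathcal D$ is homotopic into $\Omega$. This has two consequences.

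First, the boundary curves of $\Omega$ are non-contractible. Otherwise one of them would bound a disk outside $\Omega$, which $\gamma^0$ could not enter. By the filling property it would also bound a disk in $\Omega$, and $\Sigma$ would be a sphere.

Second, in the cover of $\Sigma$ associated with $\Omega$, each lift of $\gamma^0$ meets the compact lift of $\Omega$ in at most one arc. The essential arcs of $\gamma^0\cap\Omega$ are therefore determined, up to isotopy in $\Omega$, by the class $\gamma$. They fill $\Omega$.

A finite-index subgroup of $\mathrm{Aut}$ fixes a neighborhood of $\mathcal D$ pointwise, and so preserves each of these arc systems. The stabilizer of a filling arc system is finite modulo boundary twists, and boundary twists commute. Hence $\mathrm{Aut}$ contains a finite-index subgroup $\mathbb Z^r$, with $r\ge1$.

This subgroup acts freely on the contractible complex $\mathcal K$. The quotient has the homotopy type of a torus, so its Euler characteristic vanishes and $e=0$. This completes the proof of (2.2).

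## 4. Large genus: asymptotics

We set
$$\sigma=\sinh\kappa,\qquad q=\frac1{1-3f},\qquad A=R\sigma-2\kappa,\qquad B=\frac{\sqrt{1+f}}{f\,\sigma^{3/2}},$$
together with $D=t\,d/dt$ and $\partial=-d/dA$. Direct differentiation gives
$$A'(\kappa)=\frac{4(\cosh\kappa+1)(\cosh\kappa-1)^2}{(1+2\cosh\kappa)^2},\qquad D=R\sigma\,\partial,\qquad Df=fRq.\tag{4.1}$$
We also have $4f^2\sigma^2=(1-3f)(1+f)$.

The function $A$ is increasing and convex in $\kappa$, with $A\sim2\kappa^5/45$ at $0$ and $A/\kappa\to\infty$ at infinity. Equation (2.4) reads
$$\theta=\frac{A}{2R\sigma}=\frac{A}{2(A+2\kappa)}.\tag{4.2}$$
It therefore has a unique solution for $0<\theta<1/2$, and $\theta\sim\kappa^4/90$ as $\kappa\to0$.

We fix $A_0<\infty$. The estimates below are uniform for $0<A\le A_0$, and $C$ denotes constants independent of $g$ and $\kappa$.

### 4.1. Boundaries of length two

Let $Q_g=\sum_nQ_g^nt^n$. A boundary of length two is tight and can be collapsed to an edge. Hence $Q_g=RV_{g,1}$ and $R^{k+1}V_{g,k+1}=(2D+k)R^kV_{g,k}$, that is,
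$$V_{g,k+1}=(2\sigma\partial+kq)\,V_{g,k}.\tag{4.3}$$
We prove that there is $c>0$ such that, for fixed $k\ge2$ and $g\to\infty$,
$$V_{g,k}\sim c\,(2\sigma)^{k-1}B\,\Gamma(d-\tfrac12)\,A^{1/2-d},\qquad d=2g-2+k,\tag{4.4}$$
and that, for fixed $k\ge1$ and all stable $(g,k)$,
$$V_{g,k}\le C\,\kappa^k\,\Gamma(d-\tfrac12)\,A^{-d}.\tag{4.5}$$
Factorial growth of this kind is predicted by instanton calculations in matrix models [19].

We use two published results. Bender and Canfield [20] showed that, for $g\ge1$, $Q_g$ is rational in $\sqrt{1-12t}$ and is equivalent at $t=1/12$ to a positive multiple of $(1-12t)^{(3-5g)/2}$. Carrell and Chapuy [21] proved that, with $Q_g^0=\delta_{g,0}$ and for $n\ge1$,
$$\begin{aligned}2(n+1)Q_g^n={}&8(2n-1)Q_g^{n-1}+(2n-3)(2n-2)(2n-1)Q_{g-1}^{n-2}\\&+6\sum_{i+j=g}\ \sum_{a+b=n-2}(2a+1)(2b+1)Q_i^aQ_j^b .\end{aligned}$$
We have $V_{0,2}=1$ and $1-8t-12t^2R^2=4f^2\sigma^2/R^2$. For $g\ge1$, the recurrence therefore becomes
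$$4\sigma^2V_{g,2}+\frac R{f^2}V_{g,1}=V_{g-1,4}+6\sum_{i=1}^{g-1}V_{i,2}V_{g-i,2}.\tag{4.6}$$

*Normal form.* For $g\ge1$, put $V_{g,1}=By_g$, and let $b_a=\partial\log(\sigma^{a-1}B)+aq/(2\sigma)$. By (4.3),
$$V_{g,k}=(2\sigma)^{k-1}B\,(\partial+b_{k-1})\cdots(\partial+b_1)\,y_g.\tag{4.7}$$
The factor $B$ was chosen so that $b_2+b_3=R/(8f^2\sigma^3)$, as one checks using $\partial f=fq/\sigma$. Set
$$b=b_1+b_2+b_3,\qquad z_g=(\partial+b)y_g,\qquad v_g=(\partial+b_1)y_g .$$
The left side of (4.6) is then $8\sigma^3Bz_g$, and for $g\ge2$
$$z_g=\partial^2z_{g-1}+(e_2\partial+e_3)\,y_{g-1}+\frac{3B}{\sigma}\sum_{i=1}^{g-1}v_iv_{g-i}.\tag{4.8}$$
Here $e_2$ and $e_3$ are polynomials in the $b_a$ and their derivatives, homogeneous of degrees $2$ and $3$ when $b_a$ and $\partial$ are given degree $1$.

*Analyticity.* By (4.1),
$$\partial x=\frac{2x^2(1+x+x^2)^2}{(1-x)^2(1-x^2)^2},$$
which is a series in $x$ with non-negative coefficients. Thus $x$ is a completely monotone function of $A$. By Bernstein's theorem it extends analytically to $\mathrm{Re}\,A>0$, with $|x(A)|\le x(\mathrm{Re}\,A)<1$. It does not vanish there, because $0$ is a fixed point of this differential equation. All the functions above are therefore analytic for $\mathrm{Re}\,A>0$.

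Say that such a function has *order* $\alpha>0$ if, near $0$, it equals $A^{-\alpha}$ times a convergent series in $A^{1/5}$. The functions $b_a$, $e_2$, $e_3$ and $B/\sigma$ have orders $1$, $2$, $3$ and $1/2$. By [20], $y_g$ has order $2g-3/2$, so $z_g$ and $v_g$ have order $2g-1/2$.

For $y$ of order $\alpha$, define
$$y^{[j]}=\frac{A_0^{\alpha+j}\,\partial^jy(A_0)}{\Gamma(\alpha+j)},\qquad\|y\|=\sup_{j\ge0}|y^{[j]}| .$$
By singularity analysis [22], $y^{[j]}$ tends to the coefficient of $\Gamma(\alpha)A^{-\alpha}$ in $y$, so $\|y\|$ is finite. The Taylor series of $y$ at $A_0$, in powers of $A_0-A$, is majorized by that of $\|y\|\,\Gamma(\alpha)A^{-\alpha}$. Consequently, for $\tilde y$ of order $\beta$ and $0<A\le A_0$,
$$(\partial y)^{[j]}=y^{[j+1]},\qquad\|y\tilde y\|\le\frac{\Gamma(\alpha)\Gamma(\beta)}{\Gamma(\alpha+\beta)}\|y\|\,\|\tilde y\|,\qquad|y(A)|\le\|y\|\,\Gamma(\alpha)A^{-\alpha}.\tag{4.9}$$

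*A uniform bound.* Let $a_g=\|z_g\|$, which is positive. A quadrangulation of genus $g$ has at least $2g$ faces, so $RV_{g,2}\ge4gV_{g,1}$. This gives $y_g(A_0)\le Cz_g(A_0)/g$, that is, $y_g^{[0]}\le Ca_g$. The equation $\partial y_g=z_g-by_g$ gives $\|\partial y_g\|\le a_g+C\|y_g\|/g$. Hence $\|y_g\|$ and $\|v_g\|$ are at most $Ca_g$, and (4.8) yields
$$\|z_g-\partial^2z_{g-1}\|\le\frac{Ca_{g-1}}{g^2}+C\sum_{1\le i\le g/2}\binom{2g}{2i}^{-1}a_ia_{g-i}.\tag{4.10}$$

In particular $a_g\le C\sum_{i=1}^{g-1}a_ia_{g-i}$. Comparison with the Catalan numbers shows that $a_g\le C_1^g$ for some $C_1\ge1$. Let
$$\rho=\max\big(1,\limsup a_g^{1/g}\big),\qquad\bar a_g=\max_{j\le g}a_j,\qquad\varepsilon=(100C_1)^{-1/2}.$$
We use $\binom{2g}{2i}\ge(g/i)^{2i}$. The terms of (4.10) with $i\le\varepsilon g$ contribute at most $C\bar a_{g-1}/g^2$. In the other terms the binomial coefficient exceeds $4^{\varepsilon g}$, so they contribute at most $C(2^{-\varepsilon}\rho)^g$. Therefore
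$$\bar a_g\le(1+C/g^2)\,\bar a_{g-1}+C(2^{-\varepsilon}\rho)^g .$$
This implies $\rho\le\max(1,2^{-\varepsilon}\rho)$. So $\rho=1$, and the same inequality now shows that $a_g$ is bounded.

*The limit.* The right side of (4.10) is thus $O(g^{-2})$. For $g>h$, uniformly in $j$,
$$z_g^{[j]}=z_h^{[j+2g-2h]}+O(1/h).$$
It follows that $c_h=\lim_jz_h^{[j]}$ converges to some $c$, and that $\sup_j|z_g^{[j]}-c|\to0$.

Each $c_g$ is positive by [20]. The quadratic term of (4.8) is non-negative for real $A$, so comparing leading coefficients at $A=0$ gives $c_g\ge(1-C/g^2)c_{g-1}$ for large $g$. Hence $c>0$.

For $k\ge2$, the expression $(\partial+b_{k-1})\cdots(\partial+b_1)y_g$ differs from $\partial^{k-2}z_g$ by a function of order $d-1/2$ and norm $O(1/g)$. With (4.7) and (4.9), this proves (4.4).

Since $\sigma\asymp\kappa$ and $B/\sigma\asymp A^{-1/2}$, we also obtain (4.5) for $g\ge1$, including $k=1$. For $g=0$, (4.5) follows from $V_{0,3}=2q$, because each application of (4.3) raises the order of the pole at $\kappa=0$ by at most four.

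### 4.2. Longer boundaries

Consider half-lengths that are $O(1/\kappa)$, so that $s_\ell\asymp\ell$. Log-convexity of $\Gamma$ gives
$$\sum_{a+b=m,\ a,b\ge1}\Gamma(a-\tfrac12)\Gamma(b-\tfrac12)\le C\,\Gamma(m-\tfrac32).\tag{4.11}$$
Insert (2.3), (4.5) and (4.11) in (3.6). All summation indices are $O(1/\kappa)$, so for fixed $k\ge2$ and large $g$,
$$r_g(m,I)\le C\,m\,\ell_2\cdots\ell_k\,\kappa^{k-3}\,\Gamma(d-\tfrac32)A^{1-d}\le C\,m\,\ell_2\cdots\ell_k\,\frac{\kappa^2}{g}\,V_{g,k}.$$
The second inequality uses (4.4) and $A\asymp\kappa^5$.

Since $\sum_{m<\ell}m\,s_{\ell-m}\le C\ell/\kappa^2$, applying (3.7) to each boundary gives
$$u_g(\ell_1,\dots,\ell_k)=s_{\ell_1}\cdots s_{\ell_k}V_{g,k}\,\big(1+O(1/g)\big).\tag{4.12}$$

We now introduce the reference function
$$M_g(\kappa)=\frac{cB}{2\sigma}\,\Gamma(2g-\tfrac52)\,A^{5/2-2g}\ \asymp\ \Gamma(2g-\tfrac52)\,A^{2-2g}.$$
Equation (4.4) gives $V_{g-k,2k}\sim(2\sigma)^{2k}M_g$. For the non-separating type with $k$ components, the right side of (2.2) is therefore
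$$\frac{u_{g-k}(\ell_1,\ell_1,\dots,\ell_k,\ell_k)}{\ell_1\cdots\ell_k}\ \sim\ M_g\prod_{i=1}^k\frac{4\sinh^2\kappa\ell_i}{\ell_i}.\tag{4.13}$$

### 4.3. Fixed number of faces

Let $g=g_n$ be as in the theorem, and let $\kappa_n$ solve (4.2) with $\theta$ replaced by $g/n$. The sequence $\kappa_n$ converges in $[0,\infty)$, and $n\asymp g/\kappa_n^4$. We prove the following transfer statement.

$(\ast\ast)$ *Let $\Phi_n$ be power series in $x$ with non-negative coefficients. Suppose that $\Phi_n(\kappa_n')/M_g(\kappa_n')\to\Lambda\in[0,\infty)$ whenever $\kappa_n'/\kappa_n\to1$. Then $[t^n]\Phi_n/F_g^n\to\Lambda$.*

First take $\Lambda>0$, and allow the more general form $\Phi_n=R^a\sum_SP_Sx^S$, with $P_S\ge0$ and $a\in\{0,2\}$. All quantities are evaluated at $\kappa=\kappa_n$. Let $S$ be a random integer with law proportional to $P_Sx^S$. Then
$$\frac{t^n[t^n]\Phi_n}{\Phi_n}=\mathbb E\,p(S),\qquad p(S)=\frac{t^n[t^n](R^ax^S)}{R^ax^S}.\tag{4.14}$$

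*The law of $S$.* Put $S_0=2gA'/A\asymp g/\kappa$ and $Y=\kappa(S-S_0)/\sqrt g$. For real $\zeta$ and $\kappa'=\kappa(1+\zeta/\sqrt g)$, the hypothesis gives
$$\mathbb E\,e^{-\zeta Y}\sim e^{\zeta\kappa S_0/\sqrt g}\left(\frac{A(\kappa)}{A(\kappa')}\right)^{2g}\sim\exp\big(-\zeta^2\kappa^2(\log A)''\big).$$
The quantity $\kappa^2(\log A)''$ converges. So $Y$ converges, in law and in moments, to a variable $Y_\infty$ whose law does not depend on $\Phi_n$.

*The kernel $p$.* From (2.1),
$$1-12t=\frac{(1-x)^4}{(1+4x+x^2)^2}.$$
The series $x=\sum_{j\ge1}x_jt^j$ has positive coefficients and a unique dominant singularity, of exponent $1/4$. Hence $x_j\asymp12^jj^{-5/4}$. In the disk $|t|\le1/12$, both $|Dx|$ and $|DR|$ are at most $C|1-12t|^{-3/4}$.

Let $\psi(\varphi)=x(te^{i\varphi})/x(t)$, which is a characteristic function. For $|\varphi|\le\pi$,
$$1-|\psi|^2\ge\frac{x_1t}{x^2}\sum_jx_jt^j\big(1-\cos(j-1)\varphi\big).$$
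Keep only the terms with $1\le j-1\le\min(\lceil\kappa^{-4}\rceil,\pi/|\varphi|)$, for which $(12t)^j$ is bounded below. Writing $\varphi=\kappa^4v$, we get
$$|\psi(\varphi)|\le\exp\big(-C^{-1}\kappa\min(v^2,|v|^{1/4})\big).\tag{4.15}$$

Near $v=0$ we have $\log\psi=i\mu_1\varphi-\mu_2\varphi^2/2+O(\kappa|v|^3)$, with $\mu_1=-D\kappa$ and $\mu_2=-D^2\kappa$. Both $\kappa^3\mu_1$ and $\kappa^7\mu_2$ have positive limits. Moreover $\mu_1S_0=2gR\sigma/A=n$, by (4.1) and the choice of $\kappa_n$.

Cauchy's formula, with (4.15) as a dominating bound, now gives a local limit theorem. Uniformly for bounded $Y$,
$$p(S)=\frac{e^{-\tau Y^2}+o(1)}{\sqrt{2\pi S_0\mu_2}},\qquad\tau=\lim\frac{g\,\mu_1^2}{2\kappa^2S_0\mu_2}\in(0,\infty).$$
Here $S_0\mu_2\asymp n^2/g$.

To control all values of $S$, apply Cauchy's formula to $D(R^ax^S)$. With (4.15), this yields
$$n\,p(S)\le C+C\int_{-\pi}^{\pi}\frac{S\,|\psi|^{S-1}\,d\varphi}{(\kappa^4+|\varphi|)^{3/4}}\le C\big(1+\sqrt{\kappa S}\big)\le C\sqrt{g\,(1+|Y|)}.$$
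We may therefore pass to the limit in (4.14):
$$[t^n]\Phi_n\sim\Lambda\,\frac{M_g(\kappa_n)\,t^{-n}}{\sqrt{2\pi S_0\mu_2}}\;\mathbb E\,e^{-\tau Y_\infty^2}.\tag{4.16}$$
The factor multiplying $\Lambda$ does not depend on $\Phi_n$.

*Normalization.* Take $\Phi_n=R^2V_{g,2}/(4n^2)$. By (4.4) and $n=2gR\sigma/A$, it has $\Lambda=1$. Its $n$-th coefficient is $(2n+1)Q_g^n/(4n^2)\sim F_g^n$. Dividing (4.16) by this special case proves $(\ast\ast)$ for $\Lambda>0$.

For $\Lambda=0$, apply the result to $V_{g-1,2}/(2\sinh\kappa_n)^2$ and to its sum with $\Phi_n$. Both have $\Lambda=1$, and we subtract.

## 5. Poisson statistics

Let $H=C_0/\kappa_n$, where $C_0$ is an arbitrary constant, large enough that $H\ge1$. We call a class *short* if its length is at most $2H$.

### 5.1. Separating multicurves

For fixed $k$, let $\mathrm{Sep}_k$ be the sum of (2.2) over all separating types with $k$ components and all half-lengths at most $10H$. If the pieces have Euler characteristics $-d_1,-d_2,\dots$, then $d_j\ge1$ and $\sum d_j=2g-2$. For given $(d_j)$, the number of types is bounded in terms of $k$.

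For $\kappa\sim\kappa_n$, the bounds (2.3), (4.5) and (4.11) give
$$\mathrm{Sep}_k\le C\Big(\kappa^2\sum_{\ell\le10H}\ell\Big)^kA^{2-2g}\sum_{(d_j)}\prod_j\Gamma(d_j-\tfrac12)\le\frac Cg\,M_g .$$
By $(\ast\ast)$,
$$[t^n]\,\mathrm{Sep}_k\,/\,F_g^n\to0.\tag{5.1}$$

Call a quadrangulation *good* if it has no separating multicurve with at most three components, all of length at most $8H$. This condition plays the role of the tangle-freeness of [23]. By (2.2) and (5.1), the uniform quadrangulation is good with probability tending to one.

*In a good quadrangulation, the short primitive classes are represented by disjoint simple cycles.* To see this, take shortest walks for two such classes, possibly equal, and suppose that they meet. Their union is a connected graph $G$ with at most $4H$ edges.

Suppose that the image of $\pi_1(G)$ in $\pi_1(\Sigma)$ is not abelian. Then two fundamental cycles of a spanning tree of $G$ do not commute. A thin neighborhood of the tree together with these two extra edges is a pair of pants or a one-holed torus, of boundary length at most $8H$. None of its boundary curves is contractible, since its fundamental group would then have an abelian image. After discarding parallel copies, these curves form a separating multicurve, contrary to goodness.

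The image is therefore abelian, hence infinite cyclic. The graph $G$ contains a non-contractible simple cycle, which is primitive and so represents a generator. Both given classes are primitive, so both equal the class of this cycle up to orientation. This proves the claim.

### 5.2. Factorial moments

Let $\gamma$ be a non-separating multicurve with $k$ short components. Call an admissible pair $(\mathcal D,\gamma)$ *exceptional* if $\mathcal D$ is not a good quadrangulation. We claim that, for large $g$, the multicurve of an exceptional pair can be completed to a separating one by adding at most three curves of length at most $20H$.

Fix shortest representatives $\gamma^0$, and choose a system of curves $\beta$ as follows.

- If $\mathcal D$ is a quadrangulation that is not good, $\beta$ is a separating multicurve that shows this.
- If some region of $\mathcal D$ is not a disk, $\beta$ is a boundary curve of that region. It has length zero and is non-contractible, by Sect. 3.3.

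Use $(\ast)$ to put $\beta$ in minimal position with $\gamma^0$. If the two are disjoint, we are in the first case, because the map cut along $\gamma^0$ has no non-contractible curve of length zero. We then add to $\gamma$ the components of $\beta$ that are new.

If they cross, the cut surface contains an essential simple arc of length at most $8H$. A neighborhood of this arc and of the boundaries it touches is a pair of pants. We add its new boundary curves, which have length at most $4H+16H$. This proves the claim.

The completed pair is admissible, by $(\ast)$, and its symmetry group is a subgroup of the original one. The exceptional pairs thus contribute to (2.2), coefficient by coefficient, at most $\sum_{j\le k+3}\mathrm{Sep}_j$. By (5.1) this is negligible.

Now let $E_1,\dots,E_m$ be disjoint sets of half-lengths at most $H$, chosen as follows. If $\theta>0$, they are fixed singletons. If $\theta=0$, they are the sets $\{\ell:2\kappa_n\ell\in I_a\}$, for fixed disjoint bounded intervals $I_a$. Put
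$$N(E_a)=\sum_{\ell\in E_a}N_\ell,\qquad\Lambda_a=\lim_n\sum_{\ell\in E_a}\frac{2\sinh^2\kappa_n\ell}{\ell}.$$
For $\theta>0$, $\Lambda_a$ is the mean (2.5). For $\theta=0$, it is the limit of Riemann sums for the integral of (1.1) over $I_a$. In both cases the limit is unchanged if $\kappa_n$ is replaced by an equivalent sequence in the summand.

Fix integers $k_a\ge0$ of sum $k\ge1$, and write $(N)_j$ for the falling factorial. On a good quadrangulation, $2^k\prod_a(N(E_a))_{k_a}$ counts the multicurves with $k_a$ components of half-length in $E_a$, listed in the order of $a$. The factor $2^k$ accounts for orientations.

The separating multicurves have vanishing expected number, by (5.1). The expected number of non-separating ones is given by (2.2), up to the exceptional pairs. Equation (4.13) and $(\ast\ast)$ therefore give
$$\mathbb E\Big[\mathbf 1_{\rm good}\prod_a\big(N(E_a)\big)_{k_a}\Big]\longrightarrow\prod_a\Lambda_a^{k_a}.$$

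These are the factorial moments of independent Poisson variables, and they determine the law. Since $\mathbb P(\mathrm{good})\to1$, the variables $N(E_a)$ converge to these Poisson variables. Finally, $\kappa_n$ tends to the solution of (2.4) when $\theta>0$, and $\kappa_n\sim(90g/n)^{1/4}$ when $\theta=0$. The theorem is proved.

## 6. Discussion and conclusion

We have obtained the short length spectrum of uniform quadrangulations in both regimes of growing genus, with a single formula for its intensity. The formula has a simple origin. In large genus the right side of (3.5) is negligible, so a tight boundary receives the weight $x^{-\ell}-x^\ell$. A closed geodesic has two sides and $\ell$ possible rootings, which gives $\lambda_\ell=(x^{-\ell}-x^\ell)^2/(2\ell)$.

Because the genus may grow arbitrarily slowly, part (ii) also holds as an iterated limit, with $n\to\infty$ first and $g\to\infty$ afterwards. This strongly suggests that the Brownian surfaces of [24] have the Mirzakhani–Petri spectrum in large genus. We have not proved the continuity of the spectrum in the scaling limit that this statement would require.

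The regime $g/n\to1/2$ is not covered here, and neither are other face degrees. The contractibility argument of Sect. 3.3 does not use the degrees of the faces, so the main missing ingredient for other families is a substitute for the recurrence (4.6). It would also be interesting to push (5.1) to longer curves and find the length of the shortest separating geodesic.

## References

[1] T. Budzinski and B. Louf, *Local limits of uniform triangulations in high genus*, Invent. Math. 223 (2021); *Local limits of bipartite maps with prescribed face degrees in high genus*, Ann. Probab. 50 (2022).

[2] T. Budzinski, G. Chapuy and B. Louf, *Distances and isoperimetric inequalities in random triangulations of high genus*, Ann. Probab. 53 (2025).

[3] M. Mirzakhani and B. Petri, *Lengths of closed geodesics on random surfaces of large genus*, Comment. Math. Helv. 94 (2019).

[4] S. Janson and B. Louf, *Short cycles in high genus unicellular maps*, Ann. Inst. H. Poincaré Probab. Stat. 58 (2022); *Unicellular maps vs. hyperbolic surfaces in large genus: simple closed curves*, Ann. Probab. 51 (2023).

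[5] S. Barazer, A. Giacchetto and M. Liu, *Length spectrum of large genus random metric maps*, Forum Math. Sigma (2025).

[6] T. Budd and T. Lions, *The tight length spectrum of large-genus random hyperbolic surfaces with many cusps*, preprint.

[7] E. Guitter, *Distance statistics in large toroidal maps*, J. Stat. Mech. (2010) P04018.

[8] B. Louf, *Planarity and non-separating cycles in uniform high genus quadrangulations with boundaries*, Probab. Theory Related Fields 182 (2022).

[9] J. Bouttier and E. Guitter, *Distance statistics in quadrangulations with a boundary, or with a self-avoiding loop*, J. Phys. A 42 (2009) 465208, arXiv:0906.4892.

[10] J. Bouttier and E. Guitter, *On irreducible maps and slices*, Combin. Probab. Comput. 23 (2014).

[11] J. Bouttier, E. Guitter and G. Miermont, *Bijective enumeration of planar bipartite maps with three tight boundaries, or how to slice pairs of pants*, Ann. H. Lebesgue 5 (2022).

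[12] J. Bouttier, E. Guitter and G. Miermont, *Enumeration of maps with tight boundaries and the Zhukovsky transformation*, arXiv:2406.13528.

[13] M. Mirzakhani, *Simple geodesics and Weil–Petersson volumes of moduli spaces of bordered Riemann surfaces*, Invent. Math. 167 (2007).

[14] J. E. Andersen, G. Borot, S. Charbonnier, A. Giacchetto, D. Lewański and C. Wheeler, *On the Kontsevich geometry of the combinatorial Teichmüller space*, arXiv:2010.11806.

[15] P. Norbury, *Counting lattice points in the moduli space of curves*, Math. Res. Lett. 17 (2010).

[16] B. Farb and D. Margalit, *A Primer on Mapping Class Groups*, Princeton University Press, 2012.

[17] J. Hass and P. Scott, *Intersections of curves on surfaces*, Israel J. Math. 51 (1985).

[18] A. Hatcher, *On triangulations of surfaces*, Topology Appl. 40 (1991); D. McCullough, *Virtually geometrically finite mapping class groups of 3-manifolds*, J. Differential Geom. 33 (1991).

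[19] M. Mariño, R. Schiappa and M. Weiss, *Nonperturbative effects and the large-order behavior of matrix models and topological strings*, Commun. Number Theory Phys. 2 (2008).

[20] E. A. Bender and E. R. Canfield, *The asymptotic number of rooted maps on a surface*, J. Combin. Theory A 43 (1986); *The number of rooted maps on an orientable surface*, J. Combin. Theory B 53 (1991).

[21] S. R. Carrell and G. Chapuy, *Simple recurrence formulas to count maps on orientable surfaces*, J. Combin. Theory A 133 (2015).

[22] P. Flajolet and R. Sedgewick, *Analytic Combinatorics*, Cambridge University Press, 2009, Chapter VI.

[23] L. Monk and J. Thomas, *The tangle-free hypothesis on random hyperbolic surfaces*, Int. Math. Res. Not. (2022).

[24] J. Bettinelli and G. Miermont, *Compact Brownian surfaces II. Orientable surfaces*, arXiv:2212.12511.
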